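\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CP}{\mathcal P}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

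\begin{document}

\title{Rational Curves on Open K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth locus of a projective klt surface with numerically
trivial canonical class contains infinitely many complete rational curves, even
after any finite set is removed, unless the surface is a torus quotient. We apply
this to $\A^1$ curves on log K3 surfaces of type I and to the fields of
definition of rational curves on K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Every projective K3 surface in characteristic $0$ contains infinitely many
rational curves. The proof was completed by Chen, Gounelas and Liedtke
\cite{CGL}, following \cite{BHT} and \cite{LL}. This theorem does not say whether
the curves can be kept away from a given point or a given $(-2)$-curve. For log
del Pezzo surfaces the corresponding problem was solved by Keel and McKernan
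\cite{KM}. On a K3 surface rational curves are rigid, so they cannot be moved off
the unwanted locus. This is the main obstacle in the following question of
X.~Chen and Y.~Zhu \cite{CZ}.

\begin{question}\label{Q}
Which log K3 surfaces $(X,D)$ carry infinitely many $\A^1$ curves in $X\setminus D$?
\end{question}

Here a log K3 surface, as defined by Iitaka \cite{I}, is a log smooth projective
pair with $h^0(K_X+D)=1$ and $\kappa(X,D)=q(X,D)=0$. It has type I if $X$ is
birational to a K3 surface and type II if $X$ is rational. Chen and Zhu settled
type II when $K_X+D=0$. They pointed out that type I was open even for a K3
surface minus finitely many points, and that a Kummer surface minus its sixteen
$(-2)$-curves has no $\A^1$ curves. Our main theorem shows that the Kummer example
is the only kind of obstruction.

\begin{defn}
A normal projective surface $S$ is a \emph{torus quotient} if there is a finite
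surjection from an abelian surface to $S$ which is \'etale over $S_\sm$.
\end{defn}

\begin{thm}[Rational curves on open Calabi--Yau surfaces]\label{MAIN}
Let $S$ be a projective klt surface with $K_S\equiv0$ over an algebraically closed
field of characteristic $0$. The following are equivalent:
\begin{enumerate}
\item $S$ is not a torus quotient;
\item $S_\sm$ contains a complete rational curve;
\item for every finite set $\Sigma\subset S$, there are infinitely many complete
rational curves in $S_\sm\setminus\Sigma$.
\end{enumerate}
\end{thm}

Over $\mathbb C$, condition (1) says that $\pi_1(S_\sm)$ is finite \cite{Ca}. The
existence theorem of \cite{CGL} quoted above is the case of a smooth K3 surface
with $\Sigma=\emptyset$.

If $(X,D)$ is a log K3 surface of type I, the image of $D$ in the minimal model of
$X$ can be contracted to rational double points. We write $\psi:X\to S$ for the
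resulting morphism.

\begin{thm}[$\A^1$ curves in type I]\label{TYPEI}
If $S$ is not a torus quotient, then $X\setminus D$ contains infinitely many
$\A^1$ curves, and indeed infinitely many complete rational curves. If $S$ is a
torus quotient and $D\supset\psi^{-1}(\Sing S)$, then it contains only finitely
many $\A^1$ curves.
\end{thm}

The construction also proves an arithmetic statement which was expected for K3
surfaces in \cite{CZ}.

\begin{thm}\label{FIELDS}
Suppose that $S$ and $\Sigma$ in Theorem \ref{MAIN} are defined over $\Qb$ and
that $S$ is not a torus quotient. Then the fields of definition of the complete
rational curves in $S_\sm\setminus\Sigma$ have unbounded degree over $\Q$.
\end{thm}

Campana asked in \cite[\S6]{Ca} for families of elliptic curves in the smooth
locus of a singular K3 surface which has no smooth uniformization. We obtain them
along the way.

\begin{cor}\label{ELL}
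If $S$ is as in Theorem \ref{MAIN} and is not a torus quotient, then
$S_\sm\setminus\Sigma$ contains infinitely many one-parameter families of complete
curves of geometric genus one. Over $\mathbb C$, its Kobayashi pseudodistance
vanishes.
\end{cor}

We follow Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL} in
lifting trees of rational curves from a prime where the Picard rank jumps. Two
further ideas are needed. First, at suitable primes the reduction has a large
automorphism group, which supplies all the components of our trees from a single
curve. Second, although every component may pass through $\Sigma$, the lifted
curve can be pushed off $\Sigma$ by changing one link in the middle of a long
chain. The change displaces the two ends by a $1$-form which has no zeros.

Automorphisms of reductions are studied in \S\ref{SECRED}, and two lemmas on
deformations are proved in \S\ref{SECCHAIN}. In \S\ref{SECSPHERE} we find a first
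curve, which may still meet the singular points. The results above are proved in
\S\ref{SECMAIN}. A statement about root lattices used in \S\ref{SECSPHERE} is
checked in \S\ref{SECROOT}.

\subsection{Remarks on Question \ref{Q}}
Theorem \ref{TYPEI} answers Question \ref{Q} for every type I pair whose interior
is the complement of curves and points in a K3 surface. The only type I pairs it
leaves undecided are those for which $S$ is a torus quotient and some curve over a
singular point of $S$ is not part of $D$. We do not discuss type II.

\subsection*{Convention and terminology}
As in \cite{CZ}, an $\A^1$ curve is a rational curve whose normalization has at
most one point over $D$. A \emph{normal K3 surface} is a projective surface $S$
with rational double points whose minimal resolution $\wt S$ is a K3 surface. The
exceptional curves span a root lattice $\Phi$ of rank $r\le19$. We write $\CS$ for
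the smooth orbifold with coarse space $S$ and $\Omega$ for its symplectic form. We
use the twisted stable maps of \cite{AV,AOV}. All our markings have nontrivial
monodromy, hence age one, so genus zero maps to $\CS$ have expected dimension $-1$.

Contracting $\Omega$ with a first order deformation of a map from a nodal curve
gives a section of the dualizing sheaf, which we call the \emph{displacement
form}. It vanishes at each smooth point whose image stays fixed. In characteristic
$0$, it vanishes identically along a family only if the image curve is constant.

We put $k=\overline{\mathbb F}_p$ and $W=W(k)$. The symbol $W'$ denotes the
integers of a finite extension of $W[1/p]$, which may be enlarged at any time.

\section{Reduction modulo $p$}\label{SECRED}

In \S\S\ref{SECRED}--\ref{SECSPHERE}, $S$ is a normal K3 surface over $\Qb$ whose
smooth locus is simply connected. In particular $\Phi$ is primitive in
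$H^2(\wt S,\Z)$. Fix an ample Cartier class $H$ and a sublattice
$\Lambda\subset\Pic(S)$ containing $H$. We shall use $\Lambda=\Z H$ and
$\Lambda=\Pic(S)$.

At every large prime, $S$ extends over $W$ with special fiber $S_0$ having the
same singularities. By specialization and semicontinuity, $\CS_0$ is simply
connected and has no global $1$-forms. Hence $\Cl(S_0)=\Pic(\CS_0)$ is torsion
free. Put
\[
V=\Cl(S_0)_\R,\qquad n=\dim V,\qquad \Gamma=\Aut(S_0).
\]
A class is \emph{liftable} if it lies in $\Lambda_\Q$. Since $p$ is large, such a
class extends to a line bundle on $\CS$ over $W$. Let $\mu$ be the minimum of
$|w^2|$ over the nonzero projections $w$ of $\Cl(S_0)$ to $\Lambda^\perp$.

By \cite{LM}, $\Aut(\wt S_0)$ is finitely generated and has a rational polyhedral
fundamental domain on the nef cone. The nef cone of $S_0$ is a face of that cone.
So it has finite hyperbolic volume modulo $\Gamma$, and the negative curves of
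$S_0$ form finitely many $\Gamma$-orbits. Also, $\Gamma$ is defined over a finite
field. Thus the subgroup which fixes finitely many given smooth points and their
tangent vectors has finite index.

\subsection{Wide reductions}

\begin{defn}
The reduction $S_0$ is \emph{wide} if $\Lambda_\R\ne V$, the limit set of $\Gamma$
generates $V/\Lambda_\R$ as a convex cone, and the limit set is not contained in
the union of two rational hyperplanes.
\end{defn}

The next proof is a local version of Nikulin's method of narrow parts \cite{N}.

\begin{lem}\label{NARROW}
There is a constant $\mu_0$, depending only on $\Phi$ and $H^2$, such that $S_0$
is wide whenever $n\ge3$, $\Lambda_\R\ne V$ and $\mu\ge\mu_0$.
\end{lem}

\begin{proof}
Identify the isotropic rays $e$ with the unit sphere of $H^\perp$. A negative
curve $C$ satisfies $C^2\ge-2$ and $H\cdot C\ge1$. It defines a closed ball
$B_C=\{e\cdot C\le0\}$. If $C$ is liftable, $B_C$ misses a ball $Q_v$ of fixed
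radius around each unit vector $v\in\Lambda^\perp$. Otherwise
$(H\cdot C)^2\ge(\mu-2)H^2$, so $B_C$ is uniformly small when $\mu$ is large. It
suffices to show that for fixed $\eta>0$ and large $\mu$, each closed ball
$Q\subset Q_v$ of radius $\eta$ meets the limit set.

Suppose that $Q$ does not. Only finitely many $B_C$ meet $Q$, because there are
finitely many orbits of walls. They cover $Q$, because the covolume is finite.
Start with a ball containing the center of $Q$. As long as possible, pass to a
ball which meets the current one and has less than half its radius. We stay well
inside $Q$ and stop at a ball $B_C$. Its boundary is covered by neighbors $B_{C'}$
of at least half its radius. No ball contains another, since $C\cdot C'\ge0$.
Hence all these walls pass within bounded distance of the point of $C^\perp$
closest to $H$. So the intersection numbers among $C$ and its neighbors are
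bounded.

These curves span $V$. Indeed, suppose that $w\ne0$ is orthogonal to all of them.
Let $h$ be the projection of $H$ to $C^\perp$, so that $h\cdot C'>0$ for every
neighbor. The line $h+\R w$ leaves the positive cone at a point of
$\partial B_C$ which lies in no $B_{C'}$, a contradiction.

Therefore the discriminant of $\Cl(S_0)$ is bounded. By Minkowski's theorem, so is
$\mu$.
\end{proof}

\begin{lem}\label{PRIMES}
For $\Lambda=\Pic(S)$, there are wide reductions at infinitely many primes.
\end{lem}

\begin{proof}
Suppose that $\mu$ is bounded at infinitely many primes. Adding classes of
$\Lambda$, we get nonliftable effective divisors of bounded degree at all these
primes. This is impossible since the Hilbert scheme is of finite type (see
\cite{LL}). So $\mu\to\infty$.

The geometric Picard rank of a K3 surface over a number field jumps at infinitely
many primes \cite{SSTT,T}. The rank of a reduction is even by the Tate conjecture
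\cite{MP}. By Lemma \ref{NARROW}, we may therefore assume that $\Lambda$ has rank
one and $\wt S$ has odd Picard rank. The endomorphism field $E$ of the
transcendental Hodge structure $T$ is then totally real of odd degree. The rank
always jumps by at least $[E:\Q]$ \cite[Theorem 1]{Ch}. So we may assume $E=\Q$.
In this case the Galois image is open in $O(T_\ell(1))$, by theorems of Tankeev
and Zarhin \cite[\S2]{Ch}.

We now argue as in \cite[\S4]{Ch}. There are finitely many possible values of
$C^2/H^2$ for a negative curve $C$. Choose a large prime $\ell$, congruent to $-1$
modulo a sufficiently divisible integer. Then all these values are nonsquare
$\ell$-adic units. Consider the rotations of $T_\ell$ whose only root of unity
eigenvalue is a simple eigenvalue $1$, with an eigenvector whose norm has odd
valuation. They form an open set which accumulates at the identity. By Chebotarev
and the Tate conjecture, there are infinitely many primes with
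\[
\Cl(S_0)\otimes\Q_\ell\cong\langle H^2\rangle\oplus\langle\ell u\rangle,
\qquad u\in\Z_\ell^\times.
\]
Such an $S_0$ has no negative curves and no isotropic classes. So $\Gamma$ is
infinite, and its limit set consists of the two irrational isotropic rays.
\end{proof}

Let $S_0$ be wide and let $\Gamma'\subset\Gamma$ have finite index. Then $\Gamma'$
fixes no nonzero class, since a fixed class is orthogonal to the limit set. Pairs
of fixed rays of hyperbolic elements of $\Gamma'$ are dense among pairs of
distinct limit points. Given curves $R$ and $R'$, take high powers of elements
whose repelling ray is outside $R^\perp\cup R'^\perp$. This shows:
\begin{equation}\label{SPREAD}
\begin{gathered}
\text{each limit point is approximated simultaneously by the rays}\\
\text{of $gR$ and $gR'$, with $g\in\Gamma'$ and both degrees large.}
\end{gathered}
\end{equation}

\subsection{Transversality}

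\begin{lem}\label{TRANS}
Let $S_0$ be wide, $\Gamma'\subset\Gamma$ of finite index, and $R\subset S_0$ a
rational curve. The number of smooth points at which $R$ and $gR$ cross
transversely is unbounded as $g$ ranges over $\Gamma'$.
\end{lem}

\begin{proof}
Lift the curves $gR$ by their tangent directions to the threefold
$\PP(T_{\wt S_0})$. We first show that the lifts are Zariski dense. Otherwise
infinitely many of them lie on an irreducible surface $Y$ which dominates $S_0$
and is stable under a subgroup of finite index.

The map $Y\to S_0$ is separable. If not, let $Y_s$ be a model of the separable
closure of $k(S_0)$ in $k(Y)$. Choose $\varphi\in k(Y_s)$ with $d\varphi\ne0$
which is a $p$-th power in $k(Y)$. Our curves map birationally to their images in
$Y_s$, so $d\varphi$ vanishes along them. Then $\ker d\varphi$ defines a rational
map $Y_s\dashrightarrow Y$ over $S_0$, which is absurd.

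The equation of $Y$ is a section of $\Sym^j\Omega^1_{\CS_0}\otimes N$ without
divisorial zeros. The class of $N$ is invariant, hence trivial. If $j\ge2$, the
discriminant is a nonzero constant, so $Y$ defines a connected \'etale cover of
$\CS_0$ of degree $j$. If $j=1$, we get a global $1$-form. Both are impossible.

Now suppose that the number in the lemma is bounded. Choose a hyperbolic
$\gamma\in\Gamma'$ whose fixed rays are outside $R^\perp$. Let
$Z=\sum_{|i|\le j}\gamma^iR$ and $d=H\cdot Z$. As $j\to\infty$, the class $Z/d$
converges to an interior point of the positive cone. So there is $c>0$,
independent of $j\gg0$, such that
\[
Z\cdot G\ge c\,d\,(H\cdot G)
\]
for every translate $G=gR$ of large degree.

Fix a very ample class on $\PP(T_{\wt S_0})$. Since $G$ is rational, its lift has
degree $O(H\cdot G)$. Counting conditions, we find a surface $Y$ of degree
$O(\sqrt d)$ containing the lift of $Z$. By density, there are $G$ of arbitrarily
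large degree whose lifts are not in $Y$.

Let $F$ be a local equation of $Z$ on $\wt S_0$. Away from $\Sing Z$, the lift of
$Z$ is defined by $(F,dF)$. So if $G$ meets $Z$ with multiplicity $I\ge2$ at a
smooth point of both, its lift meets $Y$ with multiplicity at least $I-1\ge I/2$.
At the singular points of $G$ or $Z$ the same ideal gives the bound $I-O_Z(1)$,
because $G\cong R$ has boundedly many singularities, of bounded type. The
transverse points contribute $O_Z(1)$ by assumption. Hence
\[
c\,d\,(H\cdot G)\le O(\sqrt d)\,(H\cdot G)+O_Z(1),
\]
which is false if we take first $d$ and then $H\cdot G$ large.
\end{proof}

\section{Two lemmas on deformations}\label{SECCHAIN}

The first lemma is an elementary form of semiregularity \cite{B}.

\begin{lem}\label{ABEL}
Let $A$ be an Artin local $W$-algebra and let $x,y$ be formal coordinates at a
smooth point $o\in S_0$. Let $G$ be a relative Cartier divisor on
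$\CS_A\setminus\{o\}$ whose class on $\CS_0$ extends to $\CS_A$. Suppose that near
$o$ it has equations $F_1$ on $\{x\ne0\}$ and $F_2$ on $\{y\ne0\}$ with
\[
F_1/F_2=1+\frac{\iota}{xy},\qquad \iota\in\m_A,\quad \iota\,\m_A=0.
\]
Then $\iota=0$.
\end{lem}

\begin{proof}
Modulo $\iota$, the bundle $\CO(G)$ extends across $o$. It agrees with the given
extension $L$ because $H^1(\CO)=0$. So $\CO(G)\otimes L^{-1}$ defines an element
of $H^1(\CS_0\setminus\{o\},\CO)\otimes(\iota)$. Its boundary in
$H^2_o(\CO)\otimes(\iota)$ is $\pm\iota/xy$, which therefore maps to zero in
$H^2(\CS_0,\CO)\otimes(\iota)$. But the Serre pairing of $1/xy$ with $\Omega$ is a
nonzero residue.
\end{proof}

\begin{defn}
A \emph{chain} is a nodal curve $P=P_1\cup\dots\cup P_N$, whose dual graph is a
path, with a map to $S_0$ of the following kind. Each $P_i$ is the normalization
of a rational curve $R_i$. Each node maps to a smooth point of $S_0$, where its two
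branches are immersed and transverse. The $R_i$ need not be distinct.
\end{defn}

Restoring the unibranch singularities of the $R_i$ gives a curve $P'$ which is
homeomorphic to $P$ and unramified over $S_0$. It has a formal neighborhood which
is formally \'etale over $S_0$, and likewise over $W$. We call it the \emph{formal
neighborhood of the chain}.

Our reductions may be supersingular and uniruled, so the next lemma needs proof.
Its bound does not depend on $N$.

\begin{lem}\label{RIGID}
Given $m$ and $\Phi$, the following holds for large $p$. Let $P$ be a chain with
all $R_i^2\le m$. Let $f$ be a family of genus zero stable maps to $S_0$ over
$k[[t]]$ whose special fiber factors through $P$, with degree at most $m$ over
each $P_i$. Then $f$ factors through $P$.
\end{lem}

\begin{proof}
The family lifts to the formal neighborhood of the chain. If the conclusion fails,
replace the family by a component whose generic fiber does not map into $P'$.
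Resolve the double points, and blow up until the reduced preimage $G=\sum G_j$ of
$P'$ has simple normal crossings. The bound on $R_i^2$ bounds the genus of the
strict transform of $R_i$ and its intersections with the exceptional curves. So it
bounds the number of blowups over each point. The form $\Omega$ gives
\[
K+G\sim\Theta=\sum a_jG_j,\qquad a_j\ge1.
\]

After base change, mark the preimage of $G$ on the generic fiber and take the
stable limit in the blown up surface. Resolve the total space minimally. Let $C_v$
be a component of the special fiber, with $n_v$ nodes and markings. We claim that
\begin{equation}\label{RH}
\deg f^*\Theta|_{C_v}\le n_v-2.
\end{equation}
This is clear if $C_v$ is contracted. Otherwise $C_v$ covers some $G_j$ with
bounded degree $d$, hence separably. Let $G_j$ meet the rest of $G$ in $c$ points.
Their preimages are nodes or markings, and by Riemann--Hurwitz there are at least
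$d(c-2)+2$ of them. The left side of \eqref{RH} is $d(c-2)$ by adjunction.

Let $e_v$ be the multiplicity of $C_v$ in $f^*\Theta$. The left side of \eqref{RH}
is also $\sum_{w\sim v}(e_w-e_v)$ plus at least $1$ for each marking on $C_v$. So
each vertex with minimal $e_v$ has at least two neighbors with the same
multiplicity. This is impossible in a finite tree.
\end{proof}

\section{Rigid spheres}\label{SECSPHERE}

For an integral curve $R\subset S$, let $\CR$ be the normalization of its reduced
preimage in $\CS$.

\begin{defn}
The curve $R$ is \emph{positive} if $\CR$ has positive orbifold Euler number. A
\emph{rigid sphere} is a map $\PP^1\to\CS$ which is an \'etale cover of some $\CR$.
\end{defn}

A curve with $R^2<0$ is positive, since $\deg K_\CR\le R^2$. The image of a
nonconstant unmarked twisted stable map of genus zero contains a positive curve.
Indeed, a leaf of the domain is not contracted and has at most one orbifold point,
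so we may apply Riemann--Hurwitz to the separable part of the map on that leaf.

If $R$ is positive, the universal cover of $\CR$ is a weighted projective line
$\PP(a,b)$ with $a\le b$ coprime. Consider the composite
\[
T=\PP(1,b)\longrightarrow\PP(a,b)\longrightarrow\CR,
\]
where the first map is $(u,w)\mapsto(u^a,w)$. We mark the orbifold point of $T$ if
$b>1$. This map is isolated among twisted maps to $\CR$: either $a=b=1$, or $a<b$
and $u^a$ spans $H^0(T,\CO(a))$. It is \'etale over $S_\sm$. Its degree $m$ and the
integer $b$ are bounded in terms of $\Phi$.

The goal of this section is the following.

\begin{prop}\label{SPHERE}
For every finite set $\Sigma\supset\Sing S$, there is a rigid sphere
$f:\PP^1\to\CS$ with image of arbitrarily large degree and with the following
property. There are two distinct points outside $\Sigma$, at each of which two
immersed branches of $f$ cross transversely.
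\end{prop}

\subsection{Lifting chains of positive curves}
Let $P$ be a chain of $\Gamma$-translates of a positive curve $R\subset S_0$, with
$N$ even. Assume that $p$ is large in terms of $\Phi$ and an upper bound for
$R^2$. Group the components into consecutive pairs. Give each pair the
multiplicity $bm$, except that one pair, called \emph{central}, may be given the
multiplicity $m$.

\begin{lem}\label{LIFT}
Take any projective equisingular lift of $S_0$ over $W$ to which the total class
of $P$, with these multiplicities, extends. Then over some $W'$ there is a genus
zero twisted stable map to the lift whose special fiber covers $P$ with these
multiplicities.

If there is no central pair, the map is unmarked. Otherwise, the only components
dominating the central pair are two copies of $T$ meeting at a node. The markings
are then one of order $b$ over each central component, or none if $b=1$.
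\end{lem}

\begin{proof}
\emph{Step 1: a family of targets.} Let $\CN$ be the formal neighborhood of the
chain over $W$, with the orbifold structure induced from $\CS$. Let $\CP$ be the
corresponding orbifold chain. At a general point of each $P_i$ choose \'etale
coordinates $x,y$ with $P_i=\{y=0\}$. Reglue a neighborhood of that point along
$\{x\ne0\}$ by $y\mapsto y+t_i/x$. This gives a smooth formal orbifold $\CN_t$ over
$W[[t_1,\dots,t_N]]$.

Consider a stable map to $\CN_t$ over an Artin ring $A$, whose degree $d$ over
$P_i$ is prime to $p$ and whose class extends to $\CS_A$. Then
\begin{equation}\label{TWIST}
t_j=0\text{ for all }j\ne i\quad\Longrightarrow\quad t_i=0.
\end{equation}
Indeed, modulo $t_i\m_A$ the regluing multiplies the local equation of the image
by $1\pm dt_i/xy$. So Lemma \ref{ABEL} gives $t_i\in t_i\m_A$.

Twisted stable maps of the given degrees to the infinitesimal neighborhoods of the
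chain in $\CN_t$ have projective coarse moduli spaces \cite{AV,AOV}. A line bundle
on $\CN_t$ which is ample on $P$ polarizes them compatibly. By Lemma \ref{RIGID},
their union is adic over $W[[t]]$. So it algebraizes to a projective
$W[[t]]$-scheme $M$. Every component of $M$ has dimension at least
$\dim W[[t]]-1=N$.

\emph{Step 2: smoothing a pair.} For one pair, with parameters $t,t'$, glue the two
copies of $T$ at one point over the node. This map is isolated in the closed fiber
by Lemma \ref{RIGID}. So its deformation ring is finite over $W[[t,t']]$, and it
has dimension at least $2$. Over a $k$-algebra every class extends, so
\eqref{TWIST} applies. It shows that the locus $p=t'=0$ is finite. Applied to the
two components separately, it shows that the locus where $p=0$ and the node
persists is finite. Hence there is a $W'$-point at which the node is smoothed.

The resulting curve $F$ is birational onto its image. Indeed, the smoothed node
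gives the only formal branch of the image divisor whose reduction contains both
branches of $P$, and this branch occurs with multiplicity one. The curve $F$ has
two orbifold points of order $b$, so it has an \'etale cover by $\PP^1$ of degree
$b$.

\emph{Step 3: a dominant component.} Make such a choice for every pair. This
determines a $W'$-point of the base. Take $F$ for the central pair and its cover
for each other pair. Consecutive curves meet transversely near the corresponding
node of $P$, and we glue them there. This gives a point of $M$ in characteristic
$0$, which we claim is isolated in its fiber. The canonical bundle of the target
has degree zero on each component. So every normal displacement vanishes, and the
image cannot move. Each component is an \'etale cover of the orbifold normalization
of its image, so the map cannot move either.

A component of $M$ through this point therefore has closed image of codimension at
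most one in the base. This image meets $\{t_2=\dots=t_N=0\}$ in dimension at least
one. By \eqref{TWIST}, $t_1$ vanishes on the intersection. So the component has a
$W'$-point over $t=0$, where $\CN_t=\CN$ maps to $\CS$.

Finally, the special fiber of this point lies in the same connected family of maps
to $\CP$ as the reduction of the curve glued above. Collapse $\CP$ onto either
central component and stabilize. The result is constant in the family, because $T$
is isolated. Since $T$ is \'etale over the nodes of $P$, the way in which the other
components are distributed among its sheets is constant too. This gives the last
assertion.
\end{proof}

\subsection{Existence of positive curves}

\begin{lem}\label{SS}
Suppose that $\wt S$ has Picard rank $20$. For infinitely many supersingular
reductions, $S_0$ contains a positive curve whose self-intersection is bounded
independently of $p$.
\end{lem}

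\begin{proof}
Let $L=\Phi^\perp\subset H^2(\wt S,\Z)$, and take $\lambda$ and $s\ne0$ from Lemma
\ref{ROOT}. Let $\Delta$ be the determinant of the transcendental lattice. At
almost every prime inert in $\Q(\sqrt{-\Delta})$, the reduction is supersingular
of Artin invariant one \cite{Sh}. Then $n=22-r$, and $\Cl(S_0)\otimes\Z_\ell\cong
L^\vee\otimes\Z_\ell$ for $\ell\ne p$. At $p$, the lattice $\Cl(S_0)$ is the sum of
$\Pic(S)\otimes\Z_p$ and $p$ times a unimodular binary form.

We want a primitive $\beta\in\Cl(S_0)$ with $\beta^2=s$, in the class glued to
$\lambda$. Lemma \ref{ROOT} gives solutions at all $\ell\ne p$. If $n\ge4$, there
is also a solution at $p$, and strong approximation for indefinite quadrics gives
$\beta$.

Let $n=3$. The number $-s\det L$ is not a square. Otherwise the positive definite
form $L$ would be isotropic at every finite place, contrary to reciprocity. Since
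$\det L$ equals $H^2\Delta$ up to squares, we can choose inert primes at which
$s/H^2$ is a square. Then there is a solution at $p$, and $-s\det L$ is a nonsquare
unit there. The only obstruction to strong approximation is the product of the
Hilbert symbols $(\theta_v,-s\det L)_v$. Here $\theta_v$ is the spinor norm of a
rotation taking a fixed rational solution to the local one \cite{CX}. At $p$, take
the product of the reflections in a vector of unit norm and in a vector of the
binary summand whose norm has valuation one. This integral rotation changes the
sign of the symbol. So $\beta$ exists.

Gluing $\beta$ to a shortest representative of $\lambda$ gives
$\delta\in\Pic(\wt S_0)$ with $\delta^2=-2$. After changing the sign and applying
the Weyl group of $\Phi$, we may assume that $\delta$ is effective and has the
following intersections. It has degree one on a single exceptional curve in each
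component supporting $\lambda$, and degree zero on the other exceptional curves.

If $S_0$ has a negative curve, we are done. Otherwise $s>0$ and $\beta$ is ample.
The lattice $\Phi+\Z\delta$ has rank at most $20$ and discriminant prime to $p$, so
it lifts to characteristic $0$ together with $\wt S_0$ \cite[\S4]{LM}. A very
general lift gives a normal K3 surface $S'$ with $\Cl(S')=\Z\beta$. An effective
divisor in the class $\delta$ has exactly one nonexceptional component $C$, of
multiplicity one. The intersections of $C$ with the exceptional curves form a
dominant weight in the same class as those of $\delta$. Since $C^2\ge-2$, this
weight has minimal norm in its class. Hence $C=\delta$.

So the image of $C$ in $S'$ is rational, with at most one orbifold point for each
component supporting $\lambda$. There are at most two such points, or three whose
orders are bounded by $(2,2,7)$ or $(2,3,5)$. Thus the image is positive, and it is
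dominated by a map $\PP^1\to\CS'$. The stable limit of this map gives a positive
component $R$ of the specialization of $C$. All curves on $S_0$ are nef, so
$R^2\le s$.
\end{proof}

\begin{lem}\label{POS}
Every $S$ contains a positive curve.
\end{lem}

\begin{proof}
Put $(S,H)$ in a complete equisingular polarized family over a smooth irreducible
base. Members of Picard rank $20$ are dense. Choose one outside the finitely many
Noether--Lefschetz divisors defined by classes whose projection to $H^\perp$ has
norm less than $\mu_0$ in absolute value. Reduce it at a large prime given by Lemma
\ref{SS}, and let $R\subset S_0$ be the positive curve. For $\Lambda=\Z H$ we have
$\mu\ge\mu_0$, by the first paragraph of the proof of Lemma \ref{PRIMES}. So $S_0$
is wide.

By Lemma \ref{TRANS}, a translate $R'$ of $R$ crosses $R$ transversely at two
points $o_1,o_2$. Let $\Gamma'$ fix these points and their tangent vectors. By
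\eqref{SPREAD}, there are $g_j\in\Gamma'$ such that a positive integral
combination of the classes $g_j(R+R')$ is a multiple of $H$. Join $g_jR$ to $g_jR'$
at $o_1$. Then join the pairs to one another at $o_2$, with the necessary
repetitions.

Lemma \ref{LIFT} gives an unmarked genus zero twisted stable map, of fixed positive
degree, on every member of the family over $W$ which reduces to $S_0$. These
members are Zariski dense. By properness, such a map exists on every member, and in
particular on $S$.
\end{proof}

\subsection{Proof of Proposition \ref{SPHERE}}
Take $\Lambda=\Pic(S)$, a positive curve $R\subset S$, and a wide reduction at a
large prime. Choose $R'$, $o_1,o_2$ and $\Gamma'$ as in the last proof. By
\eqref{SPREAD}, we can find $g_j\in\Gamma'$ and a linear form $v$ on
$V/\Lambda_\R$ with two properties. The classes $g_j(R+R')$ generate $V/\Lambda_\R$
as a cone. For each $j$, the numbers $v(g_jR)$ and $v(g_jR')$ are nonzero and of
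the same sign.

The classes $bm\,g_j(R+R')$ generate a lattice in $V/\Lambda_\R$, and every element
of it is a combination of them with arbitrarily large positive coefficients. Since
$R$ is liftable, this lattice contains $m(gR+R)$ for all $g$ in a congruence
subgroup of $\Gamma'$. By Lemma \ref{TRANS}, choose such a $g$ so that $gR$ crosses
$R$ transversely at three further points $o_3,o_4,o_5$ outside the reduction of
$\Sigma$. Changing the sign of $v$, assume $v(gR)\ge0$.

Form a chain with central pair $(gR,R)$, joined at $o_3$. Using $o_2$, attach the
pairs with $v>0$ on the side of $gR$ and those with $v<0$ on the side of $R$.
Repeat them so that the total class is liftable. Apply Lemma \ref{LIFT}, and let
$T_1,T_2$ be the central components.

The generic fiber is irreducible. Otherwise one of its nodes cuts the special fiber
into two parts with liftable classes. Consider the part not containing $T_2$. It is
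not contracted, by stability. If it lies on the negative side, $v$ is negative on
it. If it lies on the other side, $v$ is positive on it, because it contains $T_1$
only if it contains that whole side. Both cases are contradictions.

Only $T_2$ has image $R$. So the node $T_1\cap T_2$ gives a formal branch of
multiplicity one in the image divisor, and the generic fiber is birational onto its
image. Its universal cover is therefore a rigid sphere, which is defined over $\Qb$
by rigidity. The transverse crossings of $T_1$ and $T_2$ at $o_4$ and $o_5$
persist. The degree can be increased by adding more pairs. \qed

\section{Proof of Theorem \ref{MAIN}}\label{SECMAIN}

Clearly (3) implies (2). A rational curve in the smooth locus of a torus quotient
would lift to the abelian surface, so (2) implies (1). Assume (1). We may enlarge
$\Sigma$ by $\Sing S$ and by a point on each curve already found. So it suffices to
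find one rational curve disjoint from $\Sigma$.

By the orbifold decomposition theorem \cite{Ca}, $S$ has a finite cover, \'etale
over $S_\sm$, by a normal K3 surface with simply connected smooth locus. We replace
$S$ by this cover. Spread $(S,\Sigma)$ out equisingularly over $\Qb$. Some
$\Qb$-fiber has the same Picard rank as $S$ \cite{A}. A rational curve in the
smooth locus of that fiber is rigid and its class extends, so it deforms to $S$
\cite{BHT,LL}. Avoiding $\Sigma$ is an open condition. Thus we may assume that
$(S,\Sigma)$ is defined over $\Qb$.

Put $\Lambda=\Pic(S)$. Let $f$ be given by Proposition \ref{SPHERE}, with image $C$
and crossings
\[
o=f(\infty)=f(0),\qquad o'=f(q)=f(q').
\]

\subsection{Links}
A \emph{link} is a copy of $f$ with an entry point and an exit point. We allow the
three choices $(0,\infty)$, $(0,q)$ and $(q',\infty)$. For a link, let
$G\cong\mathbb G_m$ be the complement of these two points. Let $\omega$ be the form
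with simple poles of residue $1$ at the entry and $-1$ at the exit.

\begin{lem}\label{TUBE}
There is $e\ge2$ such that, for each link and all large $p$, the map $f|_G$ has a
formal deformation $\varphi(z,\tau)$ over $W[[\tau]]$ with
\[
\varphi^*\Omega\equiv e\tau^{e-1}d\tau\wedge\omega\pmod{\tau^e},
\]
and with a power of $\tau$ in the ideal of $\varphi^{-1}(\Sigma)$.
\end{lem}

\begin{proof}
Close up the first link to a cycle, and join the other two into a cycle. These are
stable maps of genus one in characteristic $0$. Their expected dimension is $0$.
Deforming $\CS$ in a direction in which their class is obstructed shows that they
move in dimension at least $1$ on $\CS$ itself. Take a nonconstant arc over
$\Qb[[\tau]]$.

The displacement form is $h(\tau)$ times a generator of the dualizing sheaf. We
have $h\ne0$, since $f$ is rigid and the nodes cannot be smoothed within a fixed
image. So the form has no zeros on the generic fiber, which therefore misses
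$\Sigma$. After changing parameters, $h=e\tau^{e-1}$ with the same $e\ge2$ for both
cycles. Restrict to $G$ and truncate modulo a high power of $\tau$. The truncation
is defined over $W$ for large $p$. It extends over $W[[\tau]]$ because $G$ is
affine, and both properties persist.
\end{proof}

Fix a wide reduction at a large prime. At $o$ and $o'$ choose formal coordinates
over $W$ in which the exit branch is $\{y=0\}$, the entry branch is $\{x=0\}$, and
$\Omega=w\,dx\wedge dy$ with $w(0,0)=1$. A deformation of the node over an Artin
ring $A$ has a unique equation
\begin{equation}\label{NODE}
F=xy-c+x\,a(x)+y\,b(y)
\end{equation}
with $c\in\m_A$, $a\in\m_A[[x]]$ and $b\in\m_A[[y]]$.

Let $\rho\in\m_A$ and $\sigma=\rho^e$. For $U\in1+\m_A\CO(G_A)$, consider the
deformed link $z\mapsto\varphi(z,\rho U(z))$. It has Laurent expansions
$x=\sigma\xi(y)$ at the entry and $y=\sigma\eta(x)$ at the exit. Here $\xi$ and
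$\eta$ are defined by treating $\rho$ as a variable, and
\begin{equation}\label{LEAD}
w\xi\,dy\equiv U^e\omega,\qquad -w\eta\,dx\equiv U^e\omega\pmod\rho.
\end{equation}
We say that the link \emph{matches} the node \eqref{NODE} at its entry, or at its
exit, if $c=\sigma\gamma$ and respectively
\begin{align}
b&=\sigma\bar b,&\xi\cdot\bigl(y+a(\sigma\xi)\bigr)&=\gamma-y\,\bar b(y),\label{ENTRY}\\
a&=\sigma\bar a,&\eta\cdot\bigl(x+b(\sigma\eta)\bigr)&=\gamma-x\,\bar a(x).\label{EXIT}
\end{align}
These equations are $F=0$ divided by $\sigma$, and $\gamma,\bar a,\bar b$ are part
of the data. Matching links and nodes glue to a flat family of maps.

A \emph{word} is a sequence of links in which each exit is glued to the next entry
at $o$ or $o'$. It may have finite length $N$ or be infinite to the right. The
$i$-th link runs from node $i-1$ to node $i$.

\begin{lem}\label{WORD}
Fix a word, $\rho\in\m_A$, $a_0\in\m_A[[x]]$ and, in the finite case,
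$b_N\in\m_A[[y]]$. The matching equations have a unique solution with $\gamma_0=1$.
\end{lem}

\begin{proof}
Modulo $\m_A$ we have $U_i=1$ and $\gamma_i=1$, and $\bar a_i,\bar b_i$ are
determined by \eqref{LEAD}. It suffices to show that the linearized system is
uniquely solvable. Its unknowns include an arbitrary regular $1$-form
$\theta_i=e\dot U_i\omega$ on each $G$. The equations prescribe
\[
\theta_i-(\dot\gamma_{i-1}/y-\dot{\bar b}_{i-1})\,w\,dy
\quad\text{and}\quad
\theta_i+(\dot\gamma_i/x-\dot{\bar a}_i)\,w\,dx
\]
at the two ends. Given $\dot\gamma_{i-1}$, they prescribe the residue of $\theta_i$
at the entry and its polar terms of order at least two at both ends. These data
determine a unique $\theta_i$. The residue at the exit then gives $\dot\gamma_i$,
and the regular terms give $\dot{\bar b}_{i-1}$ and $\dot{\bar a}_i$.
\end{proof}

By passing to the limit, the lemma holds over complete local rings. Let
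$B(\rho,a_0)$ be the value of $b_0=\rho^e\bar b_0$ for the infinite word
$(0,\infty)(0,\infty)\cdots$.

\begin{lem}\label{DECAY}
Suppose that a word begins with $j$ copies of $(0,\infty)$ followed by $(0,q)$. For
a solution over $W'$ with $\rho\ne0$, we have
\[
b_0=B(\rho,a_0)+\sigma^{j+1}u(y),\qquad u\in W'[[y]]^\times.
\]
\end{lem}

\begin{proof}
Compare it with the solution for the infinite word with the same $\rho$ and $a_0$.
Let $d_i$ be the difference of the two values of $\bar b_i$. The forms $\omega$ of
the links $(0,q)$ and $(0,\infty)$ differ by $dz/(z-q)$, which is nonzero at $0$.
So $d_j$ is a unit.

Suppose that $d_i$ is $\sigma^{j-i}$ times a unit. On the first $i$ links, the two
solutions satisfy the same system, except for the value of $b_i$ in \eqref{EXIT}.
This changes $\eta$ by $-\sigma d_i(0)\eta/x$ modulo $\sigma^{j-i+1}\m_{W'}$, a
term with a double pole. In the linearized system, $\theta_1,\dots,\theta_{i-1}$
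vanish, and $\theta_i$ has a double pole at the exit and no other pole. Such a form
on $\PP^1$ has no zeros. So $d_{i-1}$ is $\sigma^{j-i+1}$ times a unit.
\end{proof}

\subsection{Caps}
A \emph{left cap} is a map $K\to\CS_0$ obtained by gluing translates $gf$ in a row
at transverse crossings. We require that the last component is $f$, with its point
$\infty$ left free, and that no initial segment of $K$, including $K$ itself, has
liftable class. A cap is an isolated stable map by Lemma \ref{RIGID}. Let $K^+$ be
obtained by attaching the formal branch $\{x=0\}$ at $\infty$. A deformation of
$K^+$ has an equation \eqref{NODE} at this last node. Right caps are defined
symmetrically, with the point $0$ left free.

\begin{lem}\label{CAP}
Let $A$ be $W'$ or a power series ring over it, and let $\delta\in\m_A[[y]]$.
Consider pairs consisting of $\rho$ and a deformation of $K^+$ such that
\begin{equation}\label{BVP}
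c=\rho^e,\qquad b=B(\rho,a)+\delta.
\end{equation}
They are represented by a nonzero finite flat $A$-algebra.
\end{lem}

\begin{proof}
These deformations have no infinitesimal automorphisms, and Schlessinger's
criterion applies. In a small extension, $b$ is determined by the data over the
quotient, because $B$ is divisible by $\rho^e$. Deformations with prescribed $b$
are controlled by $H^0$ and $H^1$ of the restriction to $K$ of the normal sheaf of
$K^+$. Its Euler characteristic is $\chi(\omega_K(\infty))=0$. The unknown $\rho$
and the equation $c=\rho^e$ add one variable and one equation. So our algebra is a
quotient of a power series ring over $A$ by as many equations as variables. It
remains to show that its closed fiber is finite.

Over an Artin $k$-algebra with $\delta=0$, we have $b\in(c)$. Modulo $c\,\m$, the
branch along $K$ has the equation $y+a(x)-c/x$. Lemma \ref{ABEL}, applied to the
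image of the part along $K$, gives $c=0$. So $\rho^e=0$ and $b=0$. We are left with
a deformation of $K$, which is isolated.
\end{proof}

Here is the key step.

\begin{prop}\label{KEY}
For each cap there is $\varepsilon>0$ with the following property. Let
$\delta=tu(y)$, where $u\in W'[[y]]^\times$ and $t\in W'$ satisfies
$0<|t|<\varepsilon$. Then the generic fiber of every solution of \eqref{BVP} over
$W'$ misses $\Sigma$. The number $\varepsilon$ does not depend on $u$ or $W'$.
\end{prop}

\begin{proof}
\emph{Step 1.} Take a solution over $W'$, for any $\delta$, and an integral first
order deformation of it, denoted by dots. Suppose that $\dot\delta$ is a nonzero
constant times a unit. We claim that the displacement form $\alpha$ has no zeros on
the generic fiber.

Every node is smoothed, since no initial segment of $K$ is liftable. So the generic
fiber is an open disk $|\zeta|<1$. The part reducing to the last node is an annulus
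$r_0<|\zeta|<1$. Its inner end corresponds to the $x$-axis and its outer end to the
$y$-axis. Write $\alpha=h(\zeta)\,d\zeta/\zeta$, so that $h(0)=0$. On the annulus,
$h$ is a unit of the local ring of the node times
\[
\dot F=-\dot c+x\,\dot a(x)+y\,\dot b(y).
\]
Since $B=\rho^e\bar b_0$ and $\rho^e\dot\rho=\rho\dot c/e$, we have
\begin{equation}\label{DOT}
\dot b\equiv\dot\delta\quad\text{modulo $\dot c$ and the coefficients of $\dot a$.}
\end{equation}
In particular $\dot F\ne0$. Let $\pi$ generate the ideal of its coefficients.

The Gauss norm $|h|_r$ is strictly increasing in $r$, because $h(0)=0$. So the
reduction of $\dot F/\pi$ vanishes on the $x$-axis. That is, $\dot c/\pi$ and
$\dot a/\pi$ reduce to zero. By \eqref{DOT}, $\dot F/\pi$ reduces to $y$ times a
unit. Hence $|h|_r=|\pi|r$ for $r$ close to $1$. The only zero of $h$ is therefore
the simple zero at the origin, which proves the claim.

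\emph{Step 2.} At each point of $\Sigma$, choose coordinates on the local
uniformizing chart and take the Weierstrass equation of the image of a solution.
Evaluate it at that point, multiply over $\Sigma$, and take the norm from the
algebra of Lemma \ref{CAP} to $A$. This gives $E(\delta)\in A$, compatible with
base change. It vanishes at a point exactly when some solution over that point
meets $\Sigma$.

Let $u,u'\in W'[[y]]$ with $u$ a unit. We claim that the locus $E(tu+t'u')=0$ in
the generic fiber contains no branch at the origin tangent to $\{t'=0\}$. Otherwise
a finite cover of this branch would carry a family of solutions with a point
mapping to a fixed point of $\Sigma$. Take a general point of the branch close to
the origin. There $|\dot t'|<|\dot t|$, so $\dot\delta$ is a nonzero constant times
a unit. But $\alpha$ vanishes at the point which maps to $\Sigma$. This contradicts
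Step 1.

\emph{Step 3.} For arbitrary $u$, write $E(tu)=\sum_iE_i(u)t^i$ with
$E_i(u)\in W'$. Let $\nu$ be the least $i$ such that $E_i(u')\ne0$ for some $u'$
over some $W'$. It exists by Step 2. For such a $u'$, the initial form of
$E(tu+t'u')$ has degree $\nu$. So Step 2 gives $E_\nu(u)\ne0$ for every unit $u$.

For a unit $u$, the polynomial $z\mapsto E_\nu\bigl(u(0)+z(u-u(0))\bigr)$ therefore
has no zeros with $|z|\le1$. Its absolute value is constant there, so
$|E_\nu(u)|=|E_\nu(1)|$. We may take $\varepsilon=|E_\nu(1)|$.
\end{proof}

\subsection{Closing the chain}\label{CLOSE}
Let $\Gamma'$ fix $o$ and its tangent vectors. For $g,g'\in\Gamma'$, the branch of
$gf$ at $\infty$ is transverse to the branch of $g'f$ at $0$. By \eqref{SPREAD},
there are nonliftable translates $g_iC$, with $g_i\in\Gamma'$, whose classes
generate $V/\Lambda_\R$ as a cone. After repeating some of them, their sum is
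liftable. Choose a linear form $v$ on $V/\Lambda_\R$ which is nonzero on each. The
translates with $v>0$, followed by $f$, form a left cap. A copy of $f$, followed by
the translates with $v<0$, forms a right cap. Join the two caps by the word
\[
(0,\infty)^j\,(0,q)\,(q',\infty)\,(0,\infty)^j,
\]
of length $N=2j+2$.

Consider $\rho$ together with deformations of the two caps, with node data
$(a_0,b_0,c_0)$ and $(a_N,b_N,c')$. Require that $c_0=\rho^e$, and that $b_0$ and
$a_N$ are the functions of $(\rho,a_0,b_N)$ given by Lemma \ref{WORD}. The proof of
Lemma \ref{CAP} applies to this system. Indeed, over a $k$-algebra it gives
$\sigma=c_0=0$, hence $b_0=a_N=0$, and then $c'=0$. So there is a solution over some
$W'$. Applying the same argument over $W'/p$ gives $|\sigma|\le|p|$. Also
$\sigma\ne0$, because the left cap is not liftable.

One equation has not been imposed, namely $c'=c_N$, where $c_N$ is given by Lemma
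\ref{WORD}. Suppose that $\iota=c'-c_N\ne0$, and work modulo $\iota\,\m_{W'}$. The
images of all the pieces form a divisor away from $o$ with liftable class. The two
branches of node $N$ satisfy equations whose ratio is $1\pm\iota/xy$, and all other
branches through $o$ extend. This contradicts Lemma \ref{ABEL}. So the pieces glue
to a genus zero stable map over $W'$. Its generic fiber is irreducible, since $v$
is positive on every proper initial segment of the chain.

The links miss $\Sigma$ by Lemma \ref{TUBE}, because $\rho\ne0$. The nodes of the
word reduce to $o$ or $o'$, which are outside the reduction of $\Sigma$. By Lemma
\ref{DECAY}, the left cap solves \eqref{BVP} with $\delta=\sigma^{j+1}u$ for a unit
$u$. The same holds for the right cap: read the word backwards, interchange $x$ and
$y$, and replace $\rho$ by $\rho\gamma_N^{1/e}$. The caps do not depend on $j$, and
$0<|\sigma^{j+1}|\le|p|^{j+1}$. So for large $j$ both caps miss $\Sigma$, by
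Proposition \ref{KEY}.

We have found a rational curve disjoint from $\Sigma$. It is defined over $\Qb$ by
rigidity. This proves Theorem \ref{MAIN}. \qed

\subsection{Proof of Theorem \ref{TYPEI}}
Let $\Delta$ be the pushforward of $D$ to the minimal model of $X$. The canonical
divisor of $X$ is effective and supported on the whole exceptional locus. So
$\kappa(\Delta)=\kappa(K_X+D)=0$. By Riemann--Roch the components of $\Delta$ span a
negative definite lattice, which justifies the definition of $\psi$. For the first
assertion, apply Theorem \ref{MAIN} with $\Sigma$ the image of $D$ and of the
exceptional locus of $\psi$. In the second case, an $\A^1$ curve in $X\setminus D$
gives a map $\A^1\to S_\sm$. This map lifts to an abelian surface, so it is
constant. Hence the curve is $\psi$-exceptional. \qed

\subsection{Proof of Theorem \ref{FIELDS}}
A fixed finite cover changes the degrees of fields of definition by a bounded
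factor. So we may work in the setting of \S\ref{CLOSE}, with $p$ fixed. By Lemma
\ref{TRANS}, there is $g\in\Gamma'$ such that $gC$ crosses $C$ transversely at a
point $o''$ of arbitrarily large degree over $\mathbb F_p$. We may assume
$v(gC)\ge0$. Choose a liftable sum of the $g_iC$ and $gC$ in which all of them
occur. Put the copies of $gf$ just before the last component $f$ of the left cap,
and glue the last copy to $f$ at $o''$ instead of $o$. The argument of
\S\ref{CLOSE} gives a rational curve missing $\Sigma$.

Consider the points of $S_0$ at which the closure of this curve has a formal branch
with reducible reduction. They are exactly $o$, $o'$ and $o''$. This set is stable
under the Frobenius of any field of definition of the curve. So the degree of that
field grows with the degree of $o''$. \qed

\subsection{Proof of Corollary \ref{ELL}}
As above, we pass to the simply connected cover and specialize to $\Qb$. The sphere
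of Proposition \ref{SPHERE} deforms back to $S$ with its crossings. The first cycle
in the proof of Lemma \ref{TUBE} moves in an algebraic family whose general member
misses $\Sigma$. This member has geometric genus one because $S$ is not uniruled.
Its degree is at least that of $C$, which is arbitrarily large. Since $C$ has two
singular points in $S_\sm$, we have $C^2>0$. So any two general members of the
family meet. The Kobayashi pseudodistance thus vanishes on a dense set, and hence
everywhere. \qed

\section{Root lattices}\label{SECROOT}

Let $\Phi$ be a primitive root sublattice of rank $r\le19$ in the K3 lattice. Put
$L=\Phi^\perp$ and $A=\Phi^\vee/\Phi\cong L^\vee/L$. For $\lambda\in A$, let its
\emph{norm} $|\lambda|^2$ be the least absolute value of the square of a
representative, and put $s=|\lambda|^2-2$. On each irreducible component of $\Phi$,
a nonzero class has a unique dominant shortest representative, which is a
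fundamental weight.

\begin{lem}\label{ROOT}
There is $\lambda\in A$ with $s\ne0$ such that:
\begin{enumerate}
\item $\lambda$ is supported on at most two components of $\Phi$, or on three
components of type $(A_1,A_1,A_6)$, $(A_1,A_2,A_3)$, $(A_1,A_2,A_4)$ or
$(A_1,A_2,D_4)$;
\item for every prime $\ell$, the class $\lambda$ contains a primitive vector of
$L^\vee\otimes\Z_\ell$ of square $s$.
\end{enumerate}
\end{lem}

\subsection{Local conditions}
Write $L\otimes\Z_\ell=U\oplus L_1$, where $U$ is unimodular and the form on $L_1$
is divisible by $\ell$. The rank of $U$ is
\[
u_\ell=22-r-\dim A/\ell A,
\]
and $u_2$ is even. If $u_2=0$, define $\chi\in A/2A$ by $\chi\cdot x\equiv x^2/2
\pmod2$ for $x\in L$. It is nonzero exactly on the components $A_{4j+1}$, $E_7$ and
$D_{4j+2}$. On the last of these it is the class of norm $1$.

We say that $\lambda$ \emph{covers} $\ell$ if $\lambda\notin\ell A$ and, when
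$\ell=2$ and $u_2=0$, also $\lambda\not\equiv\chi$. Condition (2) holds at $\ell$
in each of the following cases:
\begin{enumerate}
\item[(a)] $u_\ell\ge3$;
\item[(b)] $\lambda$ covers $\ell$;
\item[(c)] $u_\ell=2$, the order of $\lambda$ is prime to $\ell$, and $s/2$ is a
unit;
\item[(d)] $u_\ell=1$, the order of $\lambda$ is prime to $\ell$, and $s$ is a unit
in the square class of $U$.
\end{enumerate}
Indeed, choose a representative $\beta_0\in L_1^\vee$, so that
$\beta_0^2\equiv s\pmod{2\Z_\ell}$. In (a), $U$ contains a hyperbolic plane. In (c)
and (d), take $\beta_0=0$ and represent $s$ by $U$. In (b), every representative is
primitive. The function $x\mapsto\beta_0\cdot x+x^2/2$ is surjective modulo $\ell$
and has no critical points, so Hensel's lemma applies.

Let $\Pi=\{\ell:u_\ell\le2\}$, and call $\ell$ \emph{critical} if $u_\ell\le1$. An
\emph{$\ell$-class} is a class of $\ell$-power order on a single component which
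covers $\ell$. One exists for each $\ell\in\Pi$. When $u_2=0$, this is because at
least two components have even discriminant. We write $J[\nu]$ for a class of norm
$\nu$ on a component $J$. We abbreviate $A_1[\frac12]$, $A_2[\frac23]$,
$A_3[\frac34]$ and $D_4[1]$ by the names of the components. All lists below follow
from the rank bound
\[
\sum_\ell(\ell-1)\dim A/\ell A\le r,
\]
applied to $\Phi$ or to the components not yet named.

\subsection{Proof of Lemma \ref{ROOT}}
If no prime is critical, take $\lambda=0$. So assume that some prime is critical.
Note that $s\ne0$ whenever $\lambda$ covers an odd prime on a single component,
since that prime divides the denominator of $s$.

\emph{Case 1: $|\Pi|\le2$.} Take the sum of one $\ell$-class for each
$\ell\in\Pi$. If $\Pi=\{2\}$, then $s=0$ only for $D_8[2]$, which we replace by
$D_8[1]$.

From now on $|\Pi|\ge3$. Then $r\ge18$, $2\in\Pi$, $|\Pi|\le4$, and at most one
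prime $\ge5$ is critical.

\emph{Case 2: $\Pi=\{\ell,\ell',\ell''\}$ with $\ell\ge5$ and $\ell'$ not
critical.} If a class on one component covers two of the primes, add a class for
the third. Otherwise, take an $\ell$-class on a component $J$ and an $\ell''$-class
on another component. Here $J=A_{\ell-1}$, or else $J\in\{A_9,A_{13}\}$ and
$u_2=0$, in which case $\ell'$ is odd. There are two $\ell$-classes on $J$ whose
norms differ by $2/\ell$, $4/5$ or $8/7$ respectively. One of them satisfies (c) at
$\ell'$.

In the remaining cases, either $\Pi=\{2,3,\ell\}$ with $2$ and $3$ critical, or
$\Pi$ is $\{2,3,5,7\}$ or $\{2,3,5,11\}$. If $r=18$, then $\Phi=4A_1+3A_2+2A_4$, and
$A_1+A_2+A_4[\frac45]$ covers $\Pi$. So let $r=19$.

\emph{Case 3: $2$ is not critical.} Then $|\Pi|=4$. Use the first applicable row of
the following table. The primes not covered satisfy (c).
\[
\renewcommand{\arraystretch}{1.25}
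\begin{array}{l|l|r}
\Phi&\lambda&s\\\hline
A_1+A_2+A_4+2A_6&A_6[\frac{12}7]&-2/7\\
\text{has components }A_2,A_4&A_2+A_4[\frac65]&-2/15\\
2A_4+A_5+A_6&A_4[\frac45]+A_4[\frac45]&-2/5\\
2A_2+A_6+A_9&A_2+A_2&-2/3
\end{array}
\]

\emph{Case 4: $2$ is critical and no prime $\ge5$ is critical.} Now
$\dim A/2A=3$. Suppose first that $\Phi$ has a component $J=A_5$ or $E_6$. If
another component has a $2$-class of norm $\frac12$, $\frac34$ or $1$, add it to
$J[\frac43]$. Then $s=-\frac16$, $\frac1{12}$ or $\frac13$, and (c) applies at the
primes $\ge5$. If there is no such class, $\Phi$ is $3A_5+A_4$, $2A_5+D_5+A_4$ or
$2A_5+A_9$. Then $A_5[\frac56]$ plus a $5$-class covers $\Pi$.

Suppose next that there is no $A_5$ or $E_6$. Then $A_2$ is a component. Take
$\lambda=A_2+\lambda'$ as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|r}
\text{components of }\Phi&\lambda'&s\\\hline
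D_5\text{ or }D_{2j}&\text{a $2$-class of norm }1,\frac54\text{ or }\frac32
 &-\frac13,\ -\frac1{12},\ \frac16\\
A_1,A_3&A_1+A_3&-1/12\\
A_1,A_9&A_9[\frac9{10}]&-13/30\\
A_1,A_1,A_4&A_1+A_4[\frac45]&-1/30\\
A_1,A_1\ \ (5\notin\Pi)&A_1&-5/6\\
A_3\ \ (7\notin\Pi)&A_3&-7/12
\end{array}
\]
If the first row does not apply, there are three components of even discriminant.
Each is $A_1$, $A_3$ or of rank at least $7$.
\begin{itemize}
\item If at least two are $A_1$, a row applies unless $\Phi=3A_1+A_2+A_{14}$. There
$A_1+A_{14}[\frac{14}{15}]$ covers $\Pi$.
\item If exactly one is $A_1$, then $A_3$ or $A_9$ occurs, and a row applies.
\item If none is $A_1$, the last row applies unless $\Phi=2A_2+3A_3+A_6$. There
$A_3+A_6[\frac67]$ and $A_3+A_6[\frac{10}7]$ cover $2$ and $7$. They have
$s=-\frac{11}{28}$ and $\frac5{28}$, so one of them satisfies (d) at $3$.
\end{itemize}

\emph{Case 5: $2$ and a prime $\ge5$ are critical.} Suppose that $A_1,A_2,A_4$ are
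components and the class on $A_1$ covers $2$. Then take $A_1+A_2+A_4[\frac45]$,
with $s=-\frac1{30}$. If $\Phi=A_1+2A_4+2A_5$, then $A_5[\frac56]+A_4[\frac45]$
covers $\Pi$. Five lattices remain. For each we list two classes which cover all of
$\Pi$ except one prime $\ell$. In each row $u_\ell=1$, and the two values of $s$
are $\ell$-adic units in different square classes. So one of them satisfies (d).
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l|c}
\Phi&\lambda&s&\ell\\\hline
3A_1+2A_2+2A_6&A_1+A_6[\frac{10}7],\ \ A_1+A_1+A_6[\frac67]&-\frac1{14},\ -\frac17&3\\
A_2+2A_4+A_5+D_4&D_4+A_4[\frac45],\ \ D_4+A_4[\frac65]&-\frac15,\ \frac15&3\\
2A_2+A_3+2A_4+D_4&D_4+A_4[\frac45],\ \ D_4+A_4[\frac65]&-\frac15,\ \frac15&3\\
A_1+3A_2+2A_4+D_4&A_2+D_4,\ \ A_1+A_2+D_4&-\frac13,\ \frac16&5\\
A_1+2A_2+2A_3+2A_4&A_2+A_3,\ \ A_1+A_2+A_3&-\frac7{12},\ -\frac1{12}&5
\end{array}
\]
This completes the proof. \qed

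\begin{thebibliography}{SSTT}

\bibitem[AOV]{AOV} D. Abramovich, M. Olsson and A. Vistoli, \emph{Twisted stable
maps to tame Artin stacks}, J. Algebraic Geom. 20 (2011).

\bibitem[AV]{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of
stable maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[A]{A} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs},
Publ. Math. IH\'ES 83 (1996).

\bibitem[B]{B} S. Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent.
Math. 17 (1972).

\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett and Y. Tschinkel, \emph{Constructing
rational curves on K3 surfaces}, Duke Math. J. 157 (2011).

\bibitem[Ca]{Ca} F. Campana, \emph{Orbifoldes \`a premi\`ere classe de Chern
nulle}, The Fano Conference, Turin, 2004; arXiv:math/0402243.

\bibitem[Ch]{Ch} F. Charles, \emph{On the Picard number of K3 surfaces over number
fields}, Algebra Number Theory 8 (2014); arXiv:1111.4117.

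\bibitem[CGL]{CGL} X. Chen, F. Gounelas and C. Liedtke, \emph{Curves on K3
surfaces}, Duke Math. J. 171 (2022).

\bibitem[CZ]{CZ} X. Chen and Y. Zhu, \emph{$\A^1$ curves on log K3 surfaces},
arXiv:1602.02204.

\bibitem[CX]{CX} J.-L. Colliot-Th\'el\`ene and F. Xu, \emph{Brauer--Manin
obstruction for integral points of homogeneous spaces and representation by
integral quadratic forms}, Compos. Math. 145 (2009).

\bibitem[I]{I} S. Iitaka, \emph{On logarithmic K3 surfaces}, Osaka J. Math. 16
(1979).

\bibitem[KM]{KM} S. Keel and J. McKernan, \emph{Rational curves on quasi-projective
surfaces}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem[LL]{LL} J. Li and C. Liedtke, \emph{Rational curves on K3 surfaces},
Invent. Math. 188 (2012).

\bibitem[LM]{LM} M. Lieblich and D. Maulik, \emph{A note on the cone conjecture for
K3 surfaces in positive characteristic}, Math. Res. Lett. 25 (2018);
arXiv:1102.3377.

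\bibitem[MP]{MP} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd
characteristic}, Invent. Math. 201 (2015).

\bibitem[N]{N} V. V. Nikulin, \emph{A remark on algebraic surfaces with polyhedral
Mori cone}, Nagoya Math. J. 157 (2000).

\bibitem[SSTT]{SSTT} A. N. Shankar, A. Shankar, Y. Tang and S. Tayou,
\emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number
fields}, Forum Math. Pi 10 (2022).

\bibitem[Sh]{Sh} I. Shimada, \emph{Transcendental lattices and supersingular
reduction lattices of a singular K3 surface}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[T]{T} S. Tayou, \emph{Picard rank jumps for K3 surfaces with bad
reduction}, Algebra Number Theory 19 (2025); arXiv:2203.09559.

\end{thebibliography}

\end{document}
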